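\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\im}{Im}
\title{P\'olya's inequality for Aharonov--Bohm operators:\\
counterexamples and the threshold in the number of holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that the Dirichlet P\'olya inequality fails for Aharonov--Bohm
operators on multiply connected planar domains. The magnetic field vanishes
on the domain, and the flux through each hole can be arbitrarily small.
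We also determine the size of the failure. Among sets with at most
$\sigma k$ holes, the largest relative deficit of the $k$th eigenvalue lies
between $c\sigma$ and $C\sigma\log^2(2+1/\sigma)$. The upper bound is uniform
in the shapes of the holes and in the fluxes. At zero flux it shows that
the planar Dirichlet conjecture is equivalent to the existence of nearly
optimal domains with $o(k)$ holes.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

P\'olya conjectured that $\lambda_k|\Omega|\ge4\pi k$ for the Dirichlet
eigenvalues of every planar domain \cite{Polya}. Tang and Wang recently
proved this for simply connected domains \cite{TW}. On such a domain, every
magnetic Laplacian with zero field is gauge equivalent to the ordinary
Laplacian. When there are holes, these operators form a family parametrized
by fluxes, and its members cannot be distinguished locally. We show that
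the inequality does not extend to this family, and we find how many holes
are needed for it to fail by a fixed factor. The original conjecture, at
zero flux, is neither proved nor disproved here.

Let $\Omega\subset\R^2=\C$ be bounded and open. A \emph{hole} is a bounded
component of $\C\setminus\Omega$, and $h(\Omega)$ is the number of holes.
Let $\alpha$ be a smooth real closed $1$-form on $\Omega$, and put
$d_\alpha=d+i\alpha$. The Aharonov--Bohm operator is defined by the closure
of the form $\|d_\alpha u\|^2$ on $C_c^\infty(\Omega)$. Denote its
eigenvalues by $\lambda_1(\Omega,\alpha)\le\lambda_2(\Omega,\alpha)\le\cdots$,
and set
\[
 N_{\Omega,\alpha}(\Lambda)=\#\{j:\lambda_j(\Omega,\alpha)\le\Lambda\},
 \qquad W=\frac{|\Omega|\Lambda}{4\pi}.
\]
We treat only the Dirichlet condition. The Neumann inequality fails for an
elementary reason: a flux outside $2\pi\Z$ removes the zero mode.

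\subsection{Failure of the inequality}

\begin{theorem}[Counterexamples]\label{thm:fail}
There is $a_0>0$ with the following property. For every $a\in(0,a_0)$ and
every sufficiently large $k$, there are a disk with at most $2k/a$ round
holes, denoted by $\Omega$, and a closed form $\alpha$ with flux $2\pi a$
through each hole, such that
\[
 \lambda_k(\Omega,\alpha)\,|\Omega|\le\Bigl(1-\frac{a^2}{\pi^2}\Bigr)4\pi k .
\]
\end{theorem}

\subsection{The size of the failure}

\begin{theorem}[Uniform bound for the excess]\label{thm:bound}
There is an absolute constant $C$ such that, whenever $h=h(\Omega)<\infty$,
\begin{equation}\label{eq:bound}
 N_{\Omega,\alpha}(\Lambda)\le W+Ch\log^2\Bigl(2+\frac Wh\Bigr)
\end{equation}
for every closed $\alpha$ and every $\Lambda>0$. For $h=0$ the last term is zero.
\end{theorem}

No regularity of the boundary is assumed. The relative error in
\eqref{eq:bound} depends only on $h/W$, so the two theorems can be
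compared directly. Define
\[
 \Theta(\sigma)=\inf\left\{\frac{\lambda_k(\Omega,\alpha)|\Omega|}{4\pi k}:
 k\ge1,\ h(\Omega)\le\sigma k,\ d\alpha=0\right\}.
\]

\begin{theorem}[The threshold]\label{thm:threshold}
There are absolute constants $c,C>0$ such that
\[
 c\,\sigma\le1-\Theta(\sigma)\le C\sigma\log^2(2+1/\sigma)
 \qquad(0<\sigma\le1).
\]
\end{theorem}

Thus P\'olya's constant is asymptotically valid when there are $o(k)$ holes,
whereas any positive number of holes per eigenvalue permits a failure by a
fixed factor.

\subsection{A consequence at zero flux}

Let $\lambda_k^*$ be the infimum of $\lambda_k(\Omega,0)|\Omega|$ over
bounded open sets.

\begin{corollary}\label{cor:opt}
P\'olya's Dirichlet conjecture holds for all bounded planar open sets if and
only if there are $k_j\to\infty$ and bounded open sets $\Omega_j$ with
\[
 \lambda_{k_j}(\Omega_j,0)|\Omega_j|=(1+o(1))\lambda_{k_j}^*,
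 \qquad h(\Omega_j)=o(k_j).
\]
\end{corollary}

\subsection{Previous work}

The conjecture holds for tiling domains \cite{Polya}. For general planar
sets, Li and Yau obtained one half of the conjectured bound \cite{LY}, and
Speciel obtained two thirds \cite{Sp}. Filonov, Levitin, Polterovich and Sher
treated disks and annuli \cite{FLPS1,FLPS2}, and Li treated spherical shells
with both boundary conditions \cite{LiD,LiN}. Small holes in a fixed host
are studied in \cite{HJLW,LiN}. Tang and Wang proved both inequalities for
simply connected planar domains, assuming a Lipschitz boundary in the
Neumann case \cite{TW,TW2}. Colbois and El Soufi related the conjecture to
the asymptotics of $\lambda_k^*$ \cite{CES}.

Semiclassical bounds for one Aharonov--Bohm pole go back to Frank and Hansson
\cite{FH}. P\'olya's inequality is known for every flux on the disk with a
central pole \cite{FLPS3} and on concentric annuli \cite{LiD}. For a nonzero
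constant field it fails, by the Landau level construction of Frank, Loss and
Weidl \cite{FLW}.

Our counterexample starts from that construction and uses the
Aharonov--Casher factorization \cite{AC}. Replacing the field by small point
fluxes doubles the energy of the lowest level, however, and brings it exactly
to P\'olya's value at leading order. The violation comes from the next term.
Unitary transport of boundary jets is the tool used by Tang and Wang; see
\cite{TW2}. The connection in Section~\ref{sec:conn} is a finite-rank version
of the Helmholtz jet system, and the case $h=0$ of Theorem~\ref{thm:bound} is
the non-strict form of their Dirichlet theorem.

\subsection{Proof strategy and organization}

Section~\ref{sec:fail} proves Theorem~\ref{thm:fail} with a periodic lattice
of fluxes and a one-mode homogenization corrector.

For Theorem~\ref{thm:bound}, we solve an auxiliary Cauchy--Riemann system
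whose source is a trial function $u$. On simply connected pieces, its index
is controlled by the Weyl term (Section~\ref{sec:conn}). We therefore cut the
auxiliary system along slits, leaving $u$ uncut. A single slit would cause an
error proportional to its length. To avoid this, we draw two opposite
horizontal slits from the top of each hole, and two from its bottom. Each
component of the system is cut along the slit on which it hardly couples to
$u$. Section~\ref{sec:cuts} constructs this splitting and a common
parametrization of the resulting boundary curves. Section~\ref{sec:proof}
completes the proofs. The appendix contains an approximation estimate for a
Hankel operator.

Inner products are antilinear in the first argument, $\|\cdot\|_1$ is the
trace norm, and $C$ denotes an absolute constant unless stated otherwise.

\section{A lattice of small fluxes}\label{sec:fail}

Let $G$ be the $\Z^2$-periodic function of mean zero with
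$\Delta G=2\pi(\sum_{\nu\in\Z^2}\delta_\nu-1)$. It equals $\log|z|$ plus a
smooth function near zero. In particular, it is bounded above and lies in
every $L^p_{\rm loc}$, $p<\infty$. Write $\langle w\rangle$ for the mean of a
periodic function. Then $\langle G\cos2\pi x\rangle=-1/(2\pi)$. For small
$a>0$ put
\[
 \Phi=aG+\tfrac12\pi a|z|^2,\qquad
 \alpha=\Phi_x\,dy-\Phi_y\,dx,\qquad \rho=e^{2aG}.
\]
Off the lattice $\Phi$ is harmonic, so $\alpha$ is closed. Its flux around
each lattice point is $2\pi a$. The $\bar z$-component of $d_\alpha$ is
$\db-\db\Phi$. Since the field vanishes, integration by parts gives, for
$u=e^{aG}f\in C_c^\infty(\C\setminus\Z^2)$,
\begin{equation}\label{eq:factor}
 \|d_\alpha u\|^2=4\int\rho\,|Lf|^2,\qquad \|u\|^2=\int\rho\,|f|^2,
 \qquad L=\db-\tfrac12\pi az .
\end{equation}

One has $[L^*,L]=\pi a$, and $L^*$ annihilates the functions
$g_j=\bar z^je^{-\pi a|z|^2/2}$. If $g$ is a finite combination of them, then
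$g,Lg,L^2g$ are orthogonal and $\|L^ig\|^2=i!\,(\pi a)^i\|g\|^2$.

\begin{lemma}[Averaging]\label{lem:avg}
For such $g$, for $0\le i,j\le2$, and for bounded periodic $w$,
\[
 \Bigl|\int(w-\langle w\rangle)\,\overline{L^ig}\,L^jg\Bigr|
 \le Ca^2\,\bigl\langle|w-\langle w\rangle|^2\bigr\rangle^{1/2}\,
 \|L^ig\|\,\|L^jg\| .
\]
\end{lemma}
\begin{proof}
By Fourier series, $w-\langle w\rangle=\Delta^2\psi$ with
$\|\psi\|_\infty\le C\langle|w-\langle w\rangle|^2\rangle^{1/2}$.
Move $\Delta^2$ onto the product, using
$\db(\bar f_1f_2)=\bar f_1Lf_2-\overline{L^*f_1}f_2$ and its conjugate.
The operators $L$ and $L^*$ raise and lower the level $L^ig$, and each of the
four derivatives contributes a factor at most $C\sqrt a$.
\end{proof}

\begin{lemma}[The corrected Landau level]\label{lem:corr}
Put $\chi=2a\pi^{-2}\sin2\pi x$ and $f=g+\chi Lg$. Uniformly in $g$,
\[
 \int\rho|Lf|^2=\pi a\Bigl(\langle\rho\rangle-\frac{2a^2}{\pi^2}+O(a^3)\Bigr)\|g\|^2,
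 \qquad
 \int\rho|f|^2=\bigl(\langle\rho\rangle+O(a^3)\bigr)\|g\|^2 ,
\]
where $\langle\rho\rangle=1+O(a^2)$.
\end{lemma}
\begin{proof}
We have $Lf=(1+\db\chi)Lg+\chi L^2g$, with $\db\chi=(2a/\pi)\cos2\pi x$, and
$\rho=1+2aG+O(a^2G^2)$. Expand both squares. Every periodic weight that occurs
is within $O(a)$ of a constant in $L^2$ of a period cell. By
Lemma~\ref{lem:avg}, replacing the weights by their means causes a relative
error $O(a^3)$. The mixed terms then vanish by orthogonality, and the terms
containing $\chi^2$ have relative size $O(a^3)$. Finally,
$\langle\rho\cos2\pi x\rangle=-a/\pi+O(a^2)$, so
\[
 \langle\rho(1+\db\chi)^2\rangle
 =\langle\rho\rangle-\frac{4a^2}{\pi^2}+\frac{2a^2}{\pi^2}+O(a^3).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fail}]
Fix $a$ so small that Lemma~\ref{lem:corr} gives
\begin{equation}\label{eq:quot}
 4\int\rho|Lf|^2\le4\pi a\Bigl(1-\frac{3a^2}{2\pi^2}\Bigr)\int\rho|f|^2,
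 \qquad \int\rho|f|^2\ge\tfrac12\|g\|^2 .
\end{equation}
Let $g$ range over the span of $g_0,\dots,g_{k-1}$, and put $t=\pi a|z|^2$.
Under the normalized densities $|g_j|^2$ and $|Lg_j|^2$, the mean of $(t-j)^2$
is $j+2$ and $3j+6$, respectively. Each of these two families is orthogonal
on every circle about the origin. For fixed $\varepsilon>0$, Chebyshev's
inequality therefore gives
\[
 \int_{t>(1+\varepsilon)k}|f|^2\le\frac{C}{\varepsilon^2k}\|g\|^2 .
\]
Cut $f$ off in an annulus of unit width outside the disk
$t\le(1+\varepsilon)k$. Since $\rho$ is bounded, the upper bound for the
quotient in \eqref{eq:quot} increases by $o(1)$ as $k\to\infty$.

The functions are now supported in a disk of area $(1+\varepsilon+o(1))k/a$,
whose boundary we choose to avoid the lattice. For fixed $k$, cut them off
between radii $r$ and $2r$ around each lattice point. The gradient of this
cutoff contributes $O(r^{2a})$ to the weighted energy, which tends to zero
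with $r$. Let $\Omega$ be the disk with closed disks of radius $r/2$ removed
around its lattice points. By \eqref{eq:factor} and the min--max principle,
for small $r$,
\[
 \lambda_k(\Omega,\alpha)|\Omega|
 \le4\pi k\Bigl(1-\frac{3a^2}{2\pi^2}\Bigr)(1+\varepsilon+o(1)).
\]
The number of holes is $(1+\varepsilon+o(1))k/a$. Take
$\varepsilon=a^2/(4\pi^2)$.
\end{proof}

\section{The auxiliary connection and its index}\label{sec:conn}

\subsection{An energy identity}

For a unitary connection $\nabla=d+A$, put
$\nabla_z=\frac12(\nabla_x-i\nabla_y)$,
$\nabla_{\bar z}=\frac12(\nabla_x+i\nabla_y)$, and
$R=[\nabla_{\bar z},\nabla_z]=[\nabla_x,\nabla_y]/(2i)$.
On a polygon $P$, Stokes' theorem gives
\begin{equation}\label{eq:weitz}
 \|\nabla_zw\|^2-\|\nabla_{\bar z}w\|^2+\int_P\langle w,Rw\rangle
 =\frac12\int_{\partial P}\im\langle w,\nabla w\rangle .
\end{equation}

Fix $n\ge1$ and $\beta=1/n$. On $\C^{n+1}$, with basis $e_0,\dots,e_n$, define
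$Te_j=(1-j/n)^{1/2}e_{j+1}$ and $Te_n=0$. Put
\[
 D=d_\alpha+i\beta(x\,dy-y\,dx),\qquad
 \widehat\nabla=D-T^*dz+T\,d\bar z .
\]
From now on $\nabla$ is the compression of $\widehat\nabla$ to
$\C^n=\operatorname{span}(e_1,\dots,e_n)$, and $e=e_1$. The curvatures are
\begin{equation}\label{eq:curv}
 \widehat R=\beta+T^*T-TT^*=(1+\beta)e_0e_0^*,\qquad R=ee^* .
\end{equation}
For $w=(u,v)\in\C\oplus\C^n$,
\[
 \widehat\nabla_zw=(D_zu-\langle e,v\rangle,\nabla_zv),\qquad
 \widehat\nabla_{\bar z}w=(D_{\bar z}u,\nabla_{\bar z}v+ue).
\]

Suppose that $P$ is divided into polygons $P'$, that $u\in C_c^\infty(P)$, and
that $v$ is Lipschitz on each $P'$. Sum \eqref{eq:weitz} for
$\widehat\nabla$ over these polygons. The boundary terms involving only $u$
cancel, and we obtain
\begin{equation}\label{eq:energy}
 \|D_zu-\langle e,v\rangle\|^2+\|\nabla_zv\|^2
 -\|\nabla_{\bar z}v+ue\|^2=q_n(u)+B(u,v),
\end{equation}
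where
\begin{align*}
 q_n(u)&=\|D_{\bar z}u\|^2-(1+\beta)\|u\|^2,\\
 B(u,v)&=\sum_{P'}\int_{\partial P'}
 \Bigl(\tfrac12\im\langle v,\nabla v\rangle-\im(\langle ue,v\rangle\,dz)\Bigr).
\end{align*}
Because $\alpha$ is closed,
\begin{equation}\label{eq:qlimit}
 q_n(u)\longrightarrow\tfrac14\|d_\alpha u\|^2-\|u\|^2\qquad(n\to\infty),
\end{equation}
uniformly on the unit sphere of any finite-dimensional subspace of
$C_c^\infty(P)$.

\subsection{Boundary conditions with a sign}

Let $P_1,\dots,P_m$ be Jordan polygons, with positively oriented piecewise
affine boundary parametrizations by $\R/\Z$. Put
$\mathcal H=\bigoplus_iH^1(P_i)$, and let
$\Gamma:\mathcal H\to H^{1/2}(\R/\Z;\C^m)$ be the trace map. For a bounded
measurable Hermitian matrix function $\mathfrak a$, define
\[
 \mathfrak b_{\mathfrak a}(F)=\frac12\int_0^1
 \bigl(\im\langle F,F'\rangle+\langle F,\mathfrak aF\rangle\bigr)d\tau .
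\]
This form is continuous on $H^{1/2}$.

\begin{lemma}\label{lem:index}
There are $c_0>0$ and a Lipschitz loop $\mathcal L(\tau)$ of real
$m$-dimensional subspaces of $\C^m$ with the following properties. Let
$\pi^\perp(\tau)$ be the real orthogonal projection onto
$\mathcal L(\tau)^\perp$.
\begin{enumerate}
\item If $\pi^\perp F=0$, then $\mathfrak b_{\mathfrak a}(F)\le-c_0\|F\|_{L^2}^2$.
\item The real-linear map $v\mapsto(\db v,\pi^\perp\Gamma v)$, from
$\mathcal H$ to $\bigoplus_iL^2(P_i)\oplus\pi^\perp H^{1/2}$, is Fredholm
with index at least $-\pi^{-1}\int_0^1\Tr\mathfrak a$.
\end{enumerate}
\end{lemma}
\begin{proof}
Solve $U'=-i\mathfrak aU$ with $U(0)=I$, and write
$U(1)=U_0\operatorname{diag}(e^{i\varphi_j})U_0^{-1}$ with $U_0$ unitary.
Choose $\theta_j\in(0,\pi]$ with $\varphi_j-\theta_j\in\pi\Z$. Put
\[
 g(\tau)=U(\tau)U_0\operatorname{diag}(e^{-i\theta_j\tau}),\qquad
 \mathcal L(\tau)=g(\tau)\R^m .
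\]
This is a closed loop of Lagrangian subspaces. If $F=gr$ with $r$ real, then
$\mathfrak b_{\mathfrak a}(F)=-\frac12\sum_j\theta_j\int r_j^2$. This proves
(1), first for Lipschitz $F$ and then by density. The Maslov index $\mu$ of
the loop is the winding number of $(\det g)^2$, so
\[
 \mu=-\frac1\pi\Bigl(\int_0^1\Tr\mathfrak a+\sum_j\theta_j\Bigr)
 \ge-\frac1\pi\int_0^1\Tr\mathfrak a-m .
\]

It remains to show that the index is $m+\mu$. The trace map has a bounded
right inverse $E$, so it suffices to consider $\db$ on $\ker\pi^\perp\Gamma$.
This kernel is the range of the projection $I-E\pi^\perp\Gamma$, which depends
continuously on a Lagrangian loop in the Lipschitz norm. On this kernel,
\eqref{eq:weitz} gives
\begin{equation}\label{eq:apriori}
 \|\partial v\|^2-\|\db v\|^2=\mathfrak b_0(\Gamma v)
 =O(\|\Gamma v\|_{L^2}^2),
\end{equation}
with a constant depending on the loop. Hence $\db$ is semi-Fredholm, and its
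index is invariant under homotopy of the loop.

Lagrangian loops with equal Maslov index are homotopic. We may thus assume
$\mathcal L=e^{i\pi\mu\tau}\R\oplus\R^{m-1}$, and the problem splits into
scalar problems. An orientation-preserving bi-Lipschitz map of $P_i$ onto the
disk turns $\db$ into an invertible multiple of $\db-\nu\partial$, with
$\|\nu\|_\infty<1$. By \eqref{eq:apriori}, all the operators
$\db-t\nu\partial$, $0\le t\le1$, are semi-Fredholm. On the disk, $\db$ with a
boundary line of Maslov index $\mu_i$ has real index $1+\mu_i$
\cite[Theorem~C.1.10]{MS}. The sum of these indices is $m+\mu$.
\end{proof}

\section{Cutting the auxiliary system}\label{sec:cuts}

Let $P$ be a connected polygon bounded by $h+1$ disjoint simple closed curves,
oriented with $P$ on the left. Assume that $\alpha$ is smooth and closed near
$\overline P$. Rotate so that all vertices have different heights. Call the
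highest and lowest vertices of each hole its \emph{apexes}.

From an apex $p$, draw horizontal segments $L_p$ and $R_p$ to the left and
right until they meet $\partial P$. We call them \emph{slits} and call their
other endpoints \emph{feet}. The $2h$ segments $L_p\cup R_p$ are disjoint.
The feet of a top apex lie on boundary curves with a higher top, and those of
a bottom apex lie on curves with a lower bottom.

\subsection{A common boundary parameter}

A \emph{pattern} is a choice of one slit at each apex. View its slits as the
edges of a planar graph whose vertices are the $h+1$ components of
$\C\setminus P$. The top slits form a spanning tree, and so do the bottom
slits. The graph is therefore connected and has no bridge. By Euler's
formula, every pattern divides $P$ into $h+1$ Jordan polygons, which we call
its \emph{pieces}.

Define a directed graph $\mathcal G$ as follows. Its vertices are the feet
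and two copies $p^-,p^+$ of each apex. Its \emph{wall edges} are the arcs of
$\partial P$ between consecutive feet and apexes; they arrive at $p^-$ and
leave from $p^+$. For each foot $f$ of $p$, there are two \emph{slit edges}
$p^-\to f$ and $f\to p^+$, representing the two sides of the slit. The
boundary of each piece of each pattern is a directed cycle of $\mathcal G$.

\begin{lemma}\label{lem:time}
The edges of $\mathcal G$ can be parametrized by arcs of $\R/\Z$,
proportionally to length, so that the boundary of every piece of every
pattern is parametrized homeomorphically by $\R/\Z$.
\end{lemma}
\begin{proof}
For $h=0$ we simply parametrize $\partial P$. Assume $h\ge1$.

\emph{Turning angles.} Give each vertex a reference direction: the direction
of the wall at a foot, rightwards at a top apex, and leftwards at a bottom
apex. For a wall edge, let $2\pi w$ be its total turning between the reference
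directions at its ends. Turns to or from the reference direction at an apex
are taken in $(-\pi,0)$. At a top apex with feet $f_L,f_R$, the walls have
directions $\varphi_R$ at $f_R$ and $\pi+\varphi_L$ at $f_L$, where
$\varphi_L,\varphi_R\in(0,\pi)$. Set
\[
\begin{array}{c|cccc}
 \text{edge}&p^-\to f_R&f_R\to p^+&p^-\to f_L&f_L\to p^+\\ \hline
 2\pi w&\varphi_R&2\pi-\varphi_R&\pi+\varphi_L&\pi-\varphi_L
\end{array}
\]
At a bottom apex, rotate this picture and its labels by $\pi$. The boundary
of a piece has total weight $w=1$, by the theorem of turning tangents.

\emph{Every directed cycle has $w\ge1$.} Add two auxiliary edges at each
apex. The \emph{passage} $p^-\to p^+$ has weight zero. The \emph{crossbar}
$f_L\to f_R$ runs along the segment and has weight
$w(f_L\to p^+)+w(p^-\to f_R)$. Consider cycles without repeated vertices
which, at each apex, use either no auxiliary edge, or one auxiliary edge and
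no slit edge. If such a cycle $\gamma$ has $b$ passages, we claim that
\begin{equation}\label{eq:claim}
 w(\gamma)+b\ge1 .
\end{equation}

We use induction on the number of slit edges. If $\gamma$ contains
$p^-\to f\to p^+$, replace these two edges by the passage. This leaves $w+b$
unchanged. If $\gamma$ contains both $p^-\to f_R$ and $f_L\to p^+$, replace
them by the passage and the crossbar. The cycle splits into two cycles of the
same kind, with the same total weight and one more passage. The induction
hypothesis gives $w(\gamma)+b+1\ge2$.

Suppose that neither operation applies. The polygonal curve $\gamma$ can then
meet itself only at an apex where it uses $p^-\to f_L$ and $f_R\to p^+$. The
two corners there lie in disjoint sectors of $P$, and cutting them off makes
the curve simple. Thus $w(\gamma)=\pm1$, and only the clockwise case needs
attention.

In that case, each component of $\C\setminus P$ that supplies a wall edge of
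$\gamma$ lies on its right, hence inside it. All these components are
therefore holes. Let $p$ be the highest of their top apexes. Every corner of
$\gamma$ lies on one of these holes, so $\gamma$ does not rise above $p$. Since
it encloses the hole containing $p$, it passes through $p$ along a wall edge.
A slit edge at $p$ would lead to a foot on a boundary curve with a higher top,
which is impossible. Hence $\gamma$ uses the passage at $p$. The same argument
applies to the lowest bottom apex. So $b\ge2$, and \eqref{eq:claim} follows.

\emph{The parameter.} Let $\eta$ be the reciprocal of the number of vertices.
The weights $w-\eta$ have nonnegative sum on every directed cycle of
$\mathcal G$. Let $s(x)$ be the least sum of $w-\eta$ over directed walks
ending at $x$, including the empty walk. For each edge $x\to y$,
\[
 w'(x\to y):=w(x\to y)+s(x)-s(y)\ge\eta .
\]
Assign to $x$ the time $\arg(\text{reference direction})/(2\pi)-s(x)$ modulo
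one, and traverse each edge in time $w'$. These times agree at the vertices,
and the total time around each piece is one.
\end{proof}

\subsection{Splitting at an apex}

Trivialize $\nabla$ along $L_p\cup R_p$ by parallel transport from $p$. In this
frame $e$ becomes a unit vector function $e(x)$. For $S\in\{L_p,R_p\}$, define
\[
 X_S:L^2(S)\to\C^n,\qquad X_Su=\int_Su(x)e(x)\,dx .
\]

\begin{lemma}\label{lem:split}
Let $0<\varepsilon\le1/8$. There is a closed subspace $Z_p\subset L^2(R_p)$ of
codimension at most $C\log^2(1/\varepsilon)$ with the following property. For
all large $n$ there are complementary orthogonal projections
$\Pi_{L_p},\Pi_{R_p}$ on $\C^n$ and matrices $M_S=\Pi_SM_S\Pi_S\ge0$ such that
\[
 \Tr M_{L_p}+\Tr M_{R_p}\le\varepsilon,\qquad
 |\langle\Pi_SX_Su,\zeta\rangle|\le\|u\|_{L^2(S)}\langle\zeta,M_S\zeta\rangle^{1/2}
\]
for $S=L_p,R_p$ and $\zeta\in\C^n$, provided that $u|_{R_p}\in Z_p$.
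\end{lemma}
\begin{proof}
Measure $x$ from $p$, omit the subscript $p$, and embed $\C^n$ in $\ell^2$.
As $n\to\infty$, the compression of $T$ converges strongly to the unilateral
shift $T_\infty$, and the adjoints converge as well. Thus, uniformly on the
segment,
\[
 e(x)\longrightarrow e^{i\phi(x)}\exp\bigl(x(T_\infty-T_\infty^*)\bigr)e_1,
\]
where $\phi$ is a primitive of $\alpha$ along the segment. The spectral measure
of $-i(T_\infty-T_\infty^*)$ at $e_1$ is the semicircle law on $[-2,2]$.

The operators $X_L,X_R$ converge in Hilbert--Schmidt norm, so $X_L^*X_R$
converges in trace norm. Up to unitary multiplications, its limit is a
compression of the Hankel operator in Lemma~\ref{lem:hankel}. Approximate the
limit within $\varepsilon/2$ by an operator of rank at most
$C\log^2(1/\varepsilon)$. Let $Z$ be the kernel of this approximation, and let
$Q$ be the orthogonal projection onto $Z$. For large $n$,
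$\|X_L^*X_RQ\|_1\le\varepsilon$.

Put $Y_L=X_LX_L^*$ and $Y_R=X_RQX_R^*$. Let $\Pi_R$ be the spectral projection
of $Y_L-Y_R$ for $(0,\infty)$, and set $\Pi_L=I-\Pi_R$ and
$M_S=\Pi_SY_S\Pi_S$. The second assertion is the Cauchy--Schwarz inequality.
For the first, the Powers--St\o rmer inequality
$\Tr(Y_L^{1/2}-Y_R^{1/2})^2\le\|Y_L-Y_R\|_1$ \cite{PS} gives
\begin{align*}
 \Tr M_L+\Tr M_R
 &=\tfrac12\bigl(\Tr Y_L+\Tr Y_R-\|Y_L-Y_R\|_1\bigr)\\
 &\le\|Y_L^{1/2}Y_R^{1/2}\|_1=\|X_L^*X_RQ\|_1 .\qedhere
\end{align*}
\end{proof}

\section{Proof of the counting bound}\label{sec:proof}

\subsection{Polygons}

\begin{proposition}\label{prop:poly}
Let $P$ and $\alpha$ be as in Section~\ref{sec:cuts}, and let $0<\delta<1$. The
number of eigenvalues below $4(1-\delta)$ is at most
\[
 \frac{|P|}\pi+Ch\log^2\frac{8h}\delta ,
\]
where the last term is zero for $h=0$.
\end{proposition}
\begin{proof}
Choose $V\subset C_c^\infty(P)$ with dimension equal to this number and with
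$\|d_\alpha u\|^2\le4(1-\delta)\|u\|^2$ on $V$. Take
$\varepsilon=\delta/(8\max\{h,1\})$ in Lemma~\ref{lem:split}. The subspace
$V_0=\{u\in V:u|_{R_p}\in Z_p\text{ for all }p\}$ has codimension at most
$Ch\log^2(1/\varepsilon)$. Fix $n$ so large that the lemma applies at every
apex and, by \eqref{eq:qlimit},
\begin{equation}\label{eq:qneg}
 q_n(u)\le-\tfrac34\delta\|u\|^2\qquad(u\in V).
\end{equation}
On any horizontal line,
$\int|u|^2dx\le\|u\|\,\|d_\alpha u\|\le2\|u\|^2$ for $u\in V$. Summing over
the slits gives
\begin{equation}\label{eq:trace}
 \varepsilon\sum_S\|u\|_{L^2(S)}^2\le\tfrac12\delta\|u\|^2 .
\end{equation}

\emph{The cut system.} The segments $L_p\cup R_p$ are disjoint and
contractible, and $U(n)$ is connected. We can therefore choose a smooth
unitary frame near $\overline P$ that is parallel along each segment and makes
$\Pi_{L_p}$ and $\Pi_{R_p}$ coordinate projections. Write $\nabla=d+A$ in this
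frame. The $j$th coordinate determines a pattern: at $p$, choose the slit $S$
for which it belongs to the range of $\Pi_S$.

Let $\mathcal H$ consist of the $\C^n$-valued functions whose $j$th coordinate
is in $H^1$ on each piece of the $j$th pattern. There are $m=n(h+1)$ pieces in
all. Parametrize their boundaries by Lemma~\ref{lem:time}.

Each wall edge $\gamma(\tau)$ is traversed simultaneously by $n$ of these
boundaries, one for each coordinate. On that block put
$\mathfrak a(\tau)=-iA(\gamma'(\tau))$. Each side of a slit $S$ is traversed
simultaneously by the coordinates in the range of $\Pi_S$. On that block put
$\mathfrak m(\tau)=M_S|dx/d\tau|/(\varepsilon|S|)$. All other entries of
$\mathfrak a$ and $\mathfrak m$ are zero. By Stokes' theorem, \eqref{eq:curv}
and Lemma~\ref{lem:split},
\begin{equation}\label{eq:totaltrace}
 \int_0^1\Tr\mathfrak a=2\int_P\Tr R=2|P|,\qquad
 \int_0^1\Tr\mathfrak m\le4h .
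\end{equation}

\emph{The boundary form.} Let $u\in V_0$, and first take $v\in\mathcal H$
Lipschitz on its pieces. Apply \eqref{eq:energy} to the division of $P$ by all
slits. On a slit $S$, let $f^+$ and $f^-$ be the traces of $\Pi_Sv$ from above
and below. The other coordinates have equal traces and cancel. The
contribution of $S$ to $B(u,v)$ is
\begin{equation}\label{eq:slit}
 \sum_\pm\pm\int_S\Bigl(\tfrac12\im\langle f^\pm,(f^\pm)'\rangle
 -\im\langle u\Pi_Se,f^\pm\rangle\Bigr)dx .
\end{equation}
Put $\xi=\Pi_SX_Su$. Let $\psi$ vanish at both ends of $S$ and satisfy
$\psi'=u\Pi_Se-\xi/|S|$, and put $F^\pm=f^\pm+\psi$. After integration by
parts, the terms quadratic in $\psi$ cancel between the two sides, and
\eqref{eq:slit} becomes
\[
 \sum_\pm\pm\frac12\int_S\im\langle F^\pm,(F^\pm)'\rangle\,dx
 -\frac1{|S|}\int_S\im\langle\xi,F^+-F^-\rangle\,dx .
\]
By Lemma~\ref{lem:split}, the absolute value of the last term is at most
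\[
 \varepsilon\|u\|_{L^2(S)}^2
 +\frac1{2\varepsilon|S|}\sum_\pm\int_S\langle F^\pm,M_SF^\pm\rangle\,dx .
\]

Let $\Psi u$ be the Lipschitz loop in $\C^m$ equal to $\psi$ on slit edges and
to zero on wall edges, and put $F=\Gamma v+\Psi u$. Since $u$ vanishes on the
walls, we have shown that
\[
 B(u,v)\le\mathfrak b_{\mathfrak a+\mathfrak m}(F)
 +\varepsilon\sum_S\|u\|^2_{L^2(S)} .
\]
Combining this with \eqref{eq:energy}, \eqref{eq:qneg} and \eqref{eq:trace}
gives
\begin{equation}\label{eq:key}
 \tfrac14\delta\|u\|^2+\|\nabla_zv\|^2
 \le\|\nabla_{\bar z}v+ue\|^2+\mathfrak b_{\mathfrak a+\mathfrak m}(F).
\end{equation}
By density, \eqref{eq:key} holds for all $v\in\mathcal H$.

\emph{The dimension count.} Take the loop given by Lemma~\ref{lem:index} for
$\mathfrak a+\mathfrak m$, and consider the map
\[
 (u,v)\longmapsto\bigl(\nabla_{\bar z}v+ue,\ \pi^\perp(\Gamma v+\Psi u)\bigr)
 \qquad\text{on }V_0\oplus\mathcal H .
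\]
It differs from $(u,v)\mapsto(\db v,\pi^\perp\Gamma v)$ by a compact operator.
By \eqref{eq:totaltrace}, its real index is at least
$2\dim_\C V_0-(2|P|+4h)/\pi$.

On its kernel, \eqref{eq:key} and Lemma~\ref{lem:index}(1) force $u=0$,
$\Gamma v=0$ and $\nabla_zv=\nabla_{\bar z}v=0$. Then
$v\in H^1_0(P;\C^n)$ has constant length, so $v=0$. The map is injective, and
its index is therefore nonpositive. Hence $\dim V_0\le(|P|+2h)/\pi$. Adding
the codimension of $V_0$ proves the proposition.
\end{proof}

\subsection{General open sets}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
The diamagnetic inequality bounds the heat trace by $|\Omega|/(4\pi t)$.
Taking $t=1/\Lambda$ gives $N_{\Omega,\alpha}(\Lambda)\le3W$. This proves
\eqref{eq:bound} when $h\ge W$.

\emph{A preliminary bound.} We show that, in all cases,
\begin{equation}\label{eq:prelim}
 N_{\Omega,\alpha}(\Lambda)\le W+Ch\log^2(2+W).
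\end{equation}
We may assume $h<W$. For $0<\delta\le1/4$, dilate so that
$\Lambda=4(1-2\delta)$. Then $|\Omega|/\pi\le(1+4\delta)W$. Approximate the
eigenfunctions by compactly supported functions. This gives a polygonal open
set $\Omega'\Subset\Omega$, bounded by disjoint simple curves, with at least
$N_{\Omega,\alpha}(\Lambda)$ eigenvalues below $4(1-\delta)$.

Fill every hole of $\Omega'$ that is contained in $\Omega$. Each remaining
hole contains a hole of $\Omega$, so the components of $\Omega'$ have at most
$h$ inner boundary curves in total. Apply Proposition~\ref{prop:poly} to each
component. If $h\ge1$, take $\delta=1/(4W)$. If $h=0$, let $\delta\to0$. This
proves \eqref{eq:prelim}.

\emph{Localization.} Let $1\le h<W$. Dilate so that $\Lambda=1$, and put
$\ell=W/h$. Cover the plane by open squares $Q$ of side $\ell^2+\ell$ centered
on a lattice of spacing $\ell^2$. Choose $\zeta_Q\in C_c^\infty(Q)$ with
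$\sum\zeta_Q^2=1$ and $\sum|\nabla\zeta_Q|^2\le C\ell^{-2}$. By averaging over
translations of the lattice, we can arrange that
$\sum_Q|\Omega\cap Q|\le(1+1/\ell)^2|\Omega|$. The localization formula
\[
 \sum_Q\|d_\alpha(\zeta_Qu)\|^2
 =\|d_\alpha u\|^2+\int\sum_Q|\nabla\zeta_Q|^2|u|^2
\]
and the min--max principle give
\[
 N_{\Omega,\alpha}(1)\le\sum_QN_{\Omega\cap Q,\alpha}(1+C\ell^{-2}).
\]
The Weyl terms on the right sum to at most $W(1+C/\ell)=W+Ch$, and each is at
most $C\ell^4$. Every hole of $\Omega\cap Q$ is a hole of $\Omega$ contained in
$Q$, so $\sum_Qh(\Omega\cap Q)\le4h$. Applying \eqref{eq:prelim} to each term
proves \eqref{eq:bound}.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Let $h\le\sigma k$ and $\Lambda=\lambda_k(\Omega,\alpha)$. If $W<k$, then
Theorem~\ref{thm:bound} gives $k-W\le Ch\log^2(2+k/h)$. The function
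$x\log^2(2+1/x)$ is increasing for $x>0$. This proves the upper bound for
$1-\Theta(\sigma)$.

For the lower bound, fix $a<\min\{a_0,1\}$. Put $k_1=\lfloor a\sigma k/2\rfloor$
and $k_2=k-k_1$. Dilate the domain of Theorem~\ref{thm:fail} for the index
$k_1$ so that $\lambda_{k_1}=4\pi$. Its area is then at most
$(1-a^2/\pi^2)k_1$. Add a disjoint square, with $\alpha=0$ on it, whose
$k_2$th eigenvalue is $4\pi$. By Weyl's law its area is $k_2+o(k)$. The union
has at most $\sigma k$ holes and satisfies $\lambda_k\le4\pi$. Letting
$k\to\infty$ gives $\Theta(\sigma)\le1-a^3\sigma/(2\pi^2)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:opt}]
Disjoint unions show that $\lambda_k^*$ is subadditive, so $\lambda_k^*/k$
converges to $\inf_k\lambda_k^*/k$ \cite{CES}. If the sets $\Omega_j$ exist,
Theorem~\ref{thm:threshold} shows that the limit is at least $4\pi$. This is
the conjecture. Conversely, if the conjecture holds, Weyl's law shows that a
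fixed square may be used for every $\Omega_j$.
\end{proof}

\section{Conclusion and further questions}

For Aharonov--Bohm operators, the largest deficit in P\'olya's inequality is
proportional to the number of holes per eigenvalue, up to a squared
logarithm. This has two consequences for the ordinary Laplacian. A proof of
the conjecture for all planar domains must use a property that fails for
some flat connection, so it cannot consist only of local gauge-covariant
arguments. And if the conjecture is false, all nearly optimal domains of
large index $k$ have at least a fixed multiple of $k$ holes.

We do not know whether the logarithm can be removed from \eqref{eq:bound}.
That would give P\'olya's inequality with the index shifted by $Ch$. It would
also be useful to find the least number of holes for which some flux violates
the inequality, and to decide whether fluxes in $\pi\Z$ can do so.

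\appendix
\section{Approximation of a Hankel operator}

\begin{lemma}\label{lem:hankel}
Let $\mathcal K$ be the operator on $L^2(0,\infty)$ with kernel
\[
 \mathcal K(s,t)=\frac1{2\pi}\int_{-2}^2\sqrt{4-\mu^2}\,e^{i\mu(s+t)}\,d\mu .
\]
For $0<\varepsilon\le1/8$, it lies within $\varepsilon$ in trace norm of an
operator of rank at most $C\log^2(1/\varepsilon)$.
\end{lemma}
\begin{proof}
Move the contour to the two segments from $-2$ to $2i$ and from $2i$ to $2$.
On them $|4-\mu^2|\le C\im\mu$. With $E_\mu(s)=e^{i\mu s}$, the kernel
$E_\mu(s)E_\mu(t)$ has trace norm $\|E_\mu\|^2=1/(2\im\mu)$. The part of the
contour where $\im\mu<\varepsilon^2$ therefore contributes at most
$C\varepsilon$.

Divide the rest into $O(\log(1/\varepsilon))$ arcs, each satisfying
$|\mu-\mu_0|\le\frac12\im\mu_0$ for some point $\mu_0$ of the arc. On such an
arc, expand
\[
 E_\mu(s)=\sum_{j\ge0}\frac{(i(\mu-\mu_0)s)^j}{j!}E_{\mu_0}(s).
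\]
Since $(2j)!\le4^j(j!)^2$, the $j$th term has norm at most
$2^{-j}\|E_{\mu_0}\|$. Truncate the factor $E_\mu(s)$ after $J$ terms. Each arc
then contributes rank at most $J$, and the total truncation error is at most
\[
 C2^{-J}\int(\im\mu)^{-1/2}|d\mu|\le C2^{-J}.
\]
Take $J=\lceil\log_2(1/\varepsilon)\rceil$, and replace $\varepsilon$ by a
small constant multiple of itself.
\end{proof}

\end{document}
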